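# Gates, geodesics and the conjugacy problem in locally reducible Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Osajda proved that two-dimensional Artin groups are metrically systolic, and deduced that their conjugacy problem is solvable. We solve the conjugacy problem in all locally reducible Artin groups. This class contains all two-dimensional Artin groups and all Artin groups with no label 3, and it has members of every dimension. In place of metric systolicity, which fails above dimension two, we prove that parabolic cosets are gated in the Cayley graph and that geodesics of the Deligne complex are followed by geodesic words. We deduce that every element can be brought to minimal length in its conjugacy class by cyclic shifts, and that all powers of a minimal element are geodesic.

## 1. Introduction

Let $A$ be the Artin group with finite generating set $S$ and labels $m_{st}\in\{2,3,\dots,\infty\}$. For $T\subseteq S$, the subgroup $A_T=\langle T\rangle$ is the Artin group on $T$ [vdL]. The set $T$ is *spherical* if its Coxeter group is finite.

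Following Charney [Ch], call $A$ **locally reducible** if no three generators have labels $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Equivalently, every spherical $T$ is a union of mutually commuting subsets of size at most two. Two-dimensional Artin groups are those with no spherical triple at all, so they are locally reducible. So are all Artin groups with no label $3$, and in particular all even Artin groups.

### Previous results

Huang and Osajda [HO19] proved that two-dimensional Artin groups are metrically systolic. They deduced that these groups and their finitely presented subgroups have quadratic Dehn function and solvable conjugacy problem. They also showed that abelian subgroups are undistorted and solvable subgroups are virtually abelian.

The other main classes with known solvable conjugacy problem are the following.

- Groups of FC type [HO21], which include the spherical and right-angled ones.
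- Some groups of Euclidean type (see the references in [HO19]).
- The groups of Haettel and Huang [HH], which are built from pieces of spherical and cyclic type.

For extra-large type there is an efficient algorithm [HR].

More is known about the word problem. It is solvable in quadratic time when no triple has labels $(2,3,3)$ or $(2,3,4)$ [BCHMR], and a recent preprint solves it in all Artin groups [OA]. The subgroups $A_T$ are always convex in the Cayley graph [CP]. To my knowledge, the conjugacy problem has remained open for locally reducible groups, and even for even Artin groups.

### New results

Let $X$ be the Cayley graph of $(A,S)$, with metric $d$ and word length $|\cdot|$. Put
$$I(x,y)=\{z: d(x,z)+d(z,y)=d(x,y)\}.$$
A *residue* of type $T$ is a coset $xA_T$, and a *line* is a residue with $|T|=1$. A set $R$ is *gated* if every $x\in A$ has a *gate* $\pi_R(x)\in R$ lying in $I(x,y)$ for all $y\in R$.

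The *Deligne complex* $D$ is the geometric realization of the poset of residues of spherical type, with the Moussong metric [CD]. For $p\in D$, let $R_p$ be the smallest residue among the vertices of the open simplex containing $p$.

**Theorem A.** *Let $A$ be locally reducible.*

1. *Every residue is gated in $X$.*
2. *If $p,o,q$ lie in this order on a geodesic of $D$, then $\pi_{R_o}(x)\in I(x,y)$ for all $x\in R_p$ and $y\in R_q$.*

A *cyclic shift* replaces $g=uv$, where $|g|=|u|+|v|$, by $vu$. Call $g$ *minimal* if it has least length in its conjugacy class. Let $C$ be the maximum of $|S|$ and the finite labels.

**Theorem B.** *Let $A$ be locally reducible.*

1. *Every element can be made minimal by finitely many cyclic shifts.*
2. *An element $g$ is minimal if and only if $|g^n|=n|g|$ for all $n\ge1$. Thus $\tau(g)=\lim|g^n|/n$ is always an integer, namely the least length of a conjugate of $g$.*
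3. *Any two conjugate minimal elements are joined by a sequence of minimal elements, each conjugate to the next by an element of length at most $C$.*

**Corollary C.** *Let $A$ be locally reducible.*

1. *The conjugacy problem in $A$ is solvable. It can be solved in time $2^{O(n)}$, and also in polynomial space.*
2. *The centralizer of each element is finitely generated, and generators can be computed.*
3. *Given $g\in A$ and $k\ge1$, one can decide whether $g$ is a $k$-th power.*
4. *Abelian subgroups are finitely generated and undistorted. Solvable subgroups are virtually abelian.*

Parts (1) and (4) extend the conjugacy theorem and the subgroup theorem of [HO19] to groups of arbitrarily large dimension. For example, they apply when the Coxeter diagram is a path on $n\ge4$ vertices with all edges labelled $4$. This group is irreducible, has no label $\infty$, contains $\mathbb Z^{\lceil 2n/3\rceil}$, and lies in none of the classes above for which the conjugacy problem was solved. As far as I know, Theorems A and B are new even for the class of two-dimensional Artin groups.

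Two features of [HO19] cannot be extended to this class. First, an Artin group with a spherical triple contains $\mathbb Z^3$, so it is not metrically systolic, by [HO19, Theorem 1.1(3),(5)]. Second, some right-angled Artin groups have finitely presented subgroups with unsolvable conjugacy problem [Br]. We make no claim about Dehn functions or biautomaticity.

### Sources of the ideas

Theorem B is modelled on results of Geck–Pfeiffer, He–Nie and Marquis for Coxeter groups. The comparison of combinatorial and CAT(0) minimal sets comes from that work; see [Ma]. Section 3 uses the ball-by-ball construction of covers familiar from work of Chalopin, Chepoi and Osajda. Its key step is an analogue of the cube condition of Garside and Dehornoy. Our parallelism of edges is the Djoković–Winkler relation.

### Conventions

Assume $|S|\ge2$, since the other cases are trivial. The exponent sum shows that $X$ is bipartite and that positive and negative words are geodesic. An oriented edge $(x,x\lambda)$ is *positive* if $\lambda\in S$ and *negative* if $\lambda\in S^{-1}$. The *name* of $s^{\pm1}$ is $s$. A *syllable* of a word is a maximal subword that is a power of one letter.

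We use the following standard consequences of the definition of a gate. The gate $\pi_R(x)$ is the unique nearest point of $R$ to $x$, the map $\pi_R$ is $1$-Lipschitz, and gated sets are convex.

For an oriented edge $e=(x,x')$, put
$$H(e)=\{u:d(u,x)<d(u,x')\}.$$
An oriented edge $f=(y,y')$ is *parallel* to $e$ if $y\in H(e)$ and $y'\notin H(e)$. Since $X$ is bipartite, this is equivalent to
$$d(x,y)=d(x',y'),\qquad d(x,y')=d(x',y)=d(x,y)+1. \tag{1.1}$$
Parallelism is reflexive and symmetric. It need not be transitive.

## 2. Two generators

Fix $s\ne t$ and write $m=m_{st}$. In this section lengths and distances are taken in the Cayley graph $X_{st}$ of $A_{st}=A_{\{s,t\}}$.

Suppose $m<\infty$. For a freely reduced word $w$, let $\ell^+(w)$ be the minimum of $m$ and the greatest length of a positive alternating subword of $w$. Define $\ell^-(w)$ in the same way using negative alternating subwords.

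**Fact 2.1** (Mairesse–Mathéus [MM, Proposition 4.3]; elementary for $m=2$). *A freely reduced word $w$ is geodesic if and only if $\ell^+(w)+\ell^-(w)\le m$. If the inequality is strict, then $w$ is the only geodesic word for its element.*

The sum $\ell^++\ell^-$ is at most the number of syllables. So freely reduced words with at most $m$ syllables are geodesic.

**Lemma 2.2.** *Let $2\le m\le\infty$ and $z\in A_{st}$.*

*(a) The elements $zs$ and $zs^{-1}$ are not both shorter than $z$. Hence the line $z\langle s\rangle$ has a unique shortest element $z[s]$, and length increases strictly along the line away from $z[s]$.*

*(b) If $z[s]\ne z\ne z[t]$, then $m<\infty$, and the first $m$ steps of the sequence $z,\ z[s],\ z[s][t],\ z[s][t][s],\dots$ are all nontrivial.*

*Proof.* Both statements are clear for the free group, so let $m<\infty$.

(a) If $zs^{-1}$ is shorter, then $z$ has a geodesic word $ws$. The word $wss$ has the same $\ell^\pm$, so it is geodesic and $zs$ is longer.

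(b) After a step along one generator, the current element has no shorter neighbour along that generator. Unless it equals $1$, it therefore has one along the other generator. So the steps remain nontrivial until $1$ is reached, and they are the syllables of a geodesic word for $z$. Since $z$ has two geodesic words, this word satisfies $\ell^++\ell^-=m$. Hence it has at least $m$ syllables. ∎

Let $\Theta_m$ be the graph whose vertices are the lines of $A_{st}$, with an edge joining $u\langle s\rangle$ to $u\langle t\rangle$ for each $u\in A_{st}$.

**Lemma 2.3.** *Let $m<\infty$, and let $e=(x,x')$ and $f=(y,y')$ be distinct parallel edges of $X_{st}$. Then they have the same sign, and their lines are at least $m$ edges apart in $\Theta_m$.*

*Proof.* Write $x'=x\lambda$ and $y'=y\mu$. Let $w$ be a geodesic word from $x$ to $y$. It is nonempty because $e\ne f$. By (1.1), the words $\lambda^{-1}w$ and $w\mu$ are geodesic, while the freely reduced word $\lambda^{-1}w\mu$ is not.

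Suppose that $\lambda^{-1}$ and $\mu$ have the same sign, say negative. Then $w$ contains a positive letter, since negative words are geodesic. The three words therefore have the same $\ell^+$, and
$$\ell^-(\lambda^{-1}w\mu)=\max\{\ell^-(\lambda^{-1}w),\ell^-(w\mu)\}.$$
This contradicts Fact 2.1. So $\lambda$ and $\mu$ have the same sign.

Lines are geodesic, so $e$ and $f$ lie on distinct lines $L,L'$. Suppose that a shortest path from $L$ to $L'$ in $\Theta_m$ has edges $u_1,\dots,u_k$ with $k<m$. For $v\in L$ and $v'\in L'$, travelling along lines through $v,u_1,\dots,u_k,v'$ spells a freely reduced word with at most $m$ syllables. Hence
$$d(v,v')=d(v,u_1)+d(u_1,u_k)+d(u_k,v').$$
It follows that $d(x,y)+d(x',y')=d(x,y')+d(x',y)$, contradicting (1.1). ∎

## 3. Residues are gated

From now on $A$ is locally reducible.

### 3.1. The construction

A *labelled graph* has directed edges labelled by $S$, with at most one incoming and one outgoing edge of each label at each vertex. For $\lambda\in S^{\pm1}$, write $y\lambda$ for the corresponding neighbour of $y$, if it exists. A *$T$-component* is a component of the subgraph consisting of all vertices and of the edges with labels in $T$.

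We construct labelled graphs $Y_0\subset Y_1\subset\cdots$, where $Y_0$ is a single vertex. The *height* $h(y)$ is the least $n$ with $y\in Y_n$. We maintain the following property.

> $(B_n)$ For each $s\ne t$ and each $\{s,t\}$-component of $Y_n$, there are an integer $k\le n$ and a label-preserving isomorphism $\kappa$ from that component onto the ball of radius $n-k$ about $1$ in $X_{st}$, such that $h(y)=k+|\kappa(y)|$.

We write $\kappa$ for all these charts; the component will be clear from context.

Suppose that $Y_n$ satisfies $(B_n)$. A *slot* is a pair $(y,\lambda)$ for which $y\lambda$ is undefined. Then $h(y)=n$, and $\kappa(y)\lambda$ lies just outside the ball in every chart involving the name of $\lambda$.

Call slots $(y,\lambda)$ and $(y',\lambda')$ *linked* if there is a pair $\{s,t\}$ containing both names such that $y,y'$ lie in one $\{s,t\}$-component and
$$\kappa(y)\lambda=\kappa(y')\lambda'.$$
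By Lemma 2.2(a), distinct linked slots have distinct names.

**Proposition 3.1.** *Being linked is an equivalence relation.*

Granting this, form $Y_{n+1}$ by adding one vertex for each class and, for each slot $(y,\lambda)$, an edge making $y\lambda$ the class of that slot. This is a labelled graph, because the slots in a class have distinct names.

Two slots with names in $\{s,t\}$ lead to the same new vertex exactly when they belong to the same $\{s,t\}$-component and define the same element in its chart. So each old component grows to the next ball, and no two components merge. A new vertex with no $s$- or $t$-edge is a component with $k=n+1$. Thus $(B_{n+1})$ holds.

### 3.2. Descending in $Y_n$

Let $y[s]$ be the lowest vertex in the $\{s\}$-component of $y$. By Lemma 2.2(a), it can be computed in any chart involving $s$. Write $y[s_1\cdots s_k]$ for $y[s_1]\cdots[s_k]$. Say that $y$ *admits* the word $s_1\cdots s_k$ if each of these $k$ steps is nontrivial. Property $(B_n)$ and Lemma 2.2(b) give the following rule.

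> (R) If $y$ admits two distinct letters $s$ and $t$, then $m_{st}<\infty$ and $y$ admits both alternating words in $s,t$ of length $m_{st}$. If $m_{st}=2$, then also $y[st]=y[ts]$.

**Lemma 3.2.** *Let $a,b,c\in S$ be distinct.*

1. *If all three labels are at least $3$, then no vertex admits both $b$ and $ac$.*
2. *If $m_{ac}=2$ and $1/m_{ab}+1/m_{bc}\le1/2$, then no vertex admits both $ab$ and $cb$, and no vertex admits both $a$ and $cbcb$.*

*Proof.* (1) Suppose $u$ admits $b$ and $ac$. By (R) it admits $aba$, so $u[a]$ admits $c$ and $ba$. This is the same configuration with the letters permuted, at a lower vertex. Repeating gives an infinite descent, which is impossible.

(2) Both $m_{ab}$ and $m_{bc}$ are at least $3$. We first note:

> $(*)$ If $w$ admits $a$ and $cbcb$, then $w[cb]$ admits $ab$ and $cb$.

Indeed, $w[c]$ admits $a$ by (R). It also admits $b$, so it admits $bab$.

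It remains to exclude a vertex admitting $ab$ and $cb$. Let $u$ be a lowest such vertex, and put $v=u[ac]=u[ca]$. The vertex $u[a]$ admits $b$ and $c$, and $u[c]$ admits $a$ and $b$. By (R), $v$ admits the alternating word $bcb\cdots$ of length $m_{bc}-1$ and the alternating word $bab\cdots$ of length $m_{ab}-1$.

If both labels are at least $4$, then $v[b]$ admits $ab$ and $cb$. Otherwise, exchanging $a$ and $c$ if necessary, we have $m_{ab}=3$ and $m_{bc}\ge6$. Then $v[b]$ admits $a$ and $cbcb$, and $(*)$ applies. Both cases contradict the choice of $u$. ∎

**Lemma 3.3.** *Let $\gamma$ be a path in $Y_n$ starting at $u$, and let $\lambda$ be a letter with name $a$. Suppose that $m_{ab}=2$ for every label $b$ on $\gamma$, and that $u\lambda$ exists. Put $\varepsilon=h(u\lambda)-h(u)$. If $h+\varepsilon\le n$ on $\gamma$, then the vertices $v\lambda$, for $v\in\gamma$, exist and form a path with the same label as $\gamma$.*

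*Proof.* In $\mathbb Z^2$, word length changes by the same amount along opposite sides of a unit square. Suppose $v$ and $v\mu$ are consecutive on $\gamma$, and $v\lambda$ exists with height $h(v)+\varepsilon$. In the chart for the names of $\lambda$ and $\mu$, the fourth corner of the square has height $h(v\mu)+\varepsilon\le n$. So the whole square lies in $Y_n$. Now use induction along $\gamma$. ∎

### 3.3. Proof of Proposition 3.1

Only transitivity needs proof. Let $(y_s,\lambda_s)$, $(y_t,\lambda_t)$, $(y_r,\lambda_r)$ be three distinct slots, with names $s,t,r$, such that the middle one is linked to the other two. Then $s\ne t\ne r$. If the outer names agree, both links take place in one chart and the conclusion is immediate. So assume that $s,t,r$ are distinct.

**Step 1: the triple $\{s,t,r\}$ is spherical.** Put $y=y_t[t]$. The element $\kappa(y_t)\lambda_t=\kappa(y_s)\lambda_s$ of $A_{st}$ has shorter neighbours along both $s$ and $t$. By Lemma 2.2(b), $m_{st}$ is finite and $y$ admits the alternating word $sts\cdots$ of length $m_{st}-1$. Likewise $m_{tr}$ is finite and $y$ admits $rtr\cdots$ of length $m_{tr}-1$. In particular $y$ admits $s$ and $r$, so $m_{rs}$ is finite too.

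Suppose the triple is not spherical. Then either all labels are at least $3$, or one label is $2$ and the reciprocals of the other two sum to at most $1/2$. Up to exchanging $s$ and $r$, there are four cases.

- All labels are at least $3$. Then $y$ admits $r$ and $st$.
- $m_{rs}=2$. Then $y$ admits $st$ and $rt$.
- $m_{st}=2$ and $m_{tr}\ge4$. Then $y$ admits $rtr$, and it admits $rsr$ by (R). So $y[r]$ admits $tr$ and $sr$.
- $m_{st}=2$ and $m_{tr}=3$. Then $m_{rs}\ge6$, so $y[r]$ admits $t$ and $srsr$.

Each case contradicts Lemma 3.2.

**Step 2: the outer slots are linked.** By local reducibility, one of $s,t,r$ commutes with the other two.

Suppose it is $s$; the case of $r$ is symmetric. The link in the $\{s,t\}$-chart, which is a ball in $\mathbb Z^2$, gives a vertex $w$ of height $n-1$ with
$$y_t=w\lambda_s,\qquad y_s=w\lambda_t.$$
Choose a path from $y_t$ to $y_r$ in their $\{t,r\}$-component. Its label represents $\lambda_t\lambda_r^{-1}$. By Lemma 3.3 with $\varepsilon=-1$, it translates along $\lambda_s^{-1}$ to a path from $w$ to $w'=y_r\lambda_s^{-1}$. The $\{t,r\}$-chart of $w$ now gives $w'\lambda_r=w\lambda_t=y_s$. Also $w'\lambda_s=y_r$. So in the $\{s,r\}$-chart of $w'$ we have $\kappa(y_s)\lambda_s=\kappa(y_r)\lambda_r$, as required.

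Suppose instead that $t$ commutes with $s$ and $r$. The two links give vertices $w,w'$ of height $n-1$ with
$$y_t=w\lambda_s=w'\lambda_r,\qquad y_s=w\lambda_t,\qquad y_r=w'\lambda_t.$$
Join $w$ to $w'$ through the centre of their $\{s,r\}$-component, by a path of height at most $n-1$. Its label represents $\lambda_s\lambda_r^{-1}$. By Lemma 3.3 with $\varepsilon=1$, it translates along $\lambda_t$ to a path from $y_s$ to $y_r$ with the same label. So the outer slots are linked. ∎

### 3.4. Proof of Theorem A(1)

In $Y=\bigcup Y_n$, every $\{s,t\}$-component is a copy of $X_{st}$. Hence $A$ acts on the vertices of $Y$ on the right. Let $y_0$ be the vertex of $Y_0$, and put $\phi(g)=h(y_0g)$. On each residue with two generators, $\phi$ is a constant plus the distance, within that residue, from one of its vertices. In particular, $\phi$ changes by $\pm1$ along each edge of $X$.

Let $R$ be a residue of type $T$. Direct its $T$-labelled edges so that $\phi$ decreases. There is no infinite directed path. Two distinct edges leaving one vertex have distinct names, by Lemma 2.2(a). Both can be continued to directed paths ending at the lowest vertex of the two-generator residue that they span. Thus the system is terminating and locally confluent. By Newman's diamond lemma and connectedness, $R$ has a unique sink $z_R$, and it is reached from every vertex of $R$.

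For $R=A$ the sink is $1$, since $\phi(1)=0$. So every $g$ is joined to $1$ by a path of length $\phi(g)$. As $\phi$ is $1$-Lipschitz, $\phi(g)=|g|$.

For general $R$, every $y\in R$ is joined to $z_R$ by a $T$-labelled path of length $|y|-|z_R|$. Hence $z_R$ is a gate for $1$. Left translation gives gates for all other points. ∎

Applied to a point of $R$, this proof also shows that $d$ restricts on $R$ to the word metric of $A_T$.

## 4. Geodesics in the Deligne complex

### 4.1. Parallel edges

**Lemma 4.1.** *Let $e=(x,x')$ be an edge and $R$ a residue. If $\pi_R(e)$ is an edge, then it is parallel to $e$. An edge $f$ of $R$ is parallel to $e$ if and only if $\pi_R(e)$ is an edge parallel to $f$.*

*Proof.* Put $u=\pi_R(x)$ and $u'=\pi_R(x')$. They are equal or adjacent. If they are equal, then $d(x,\cdot)-d(x',\cdot)$ is constant on $R$, so no edge of $R$ is parallel to $e$.

Otherwise the gate property gives $x\in H(u,u')$ and $x'\notin H(u,u')$, so the two edges are parallel. In particular $d(x,u)=d(x',u')$. The gate property then gives $H(e)\cap R=H(u,u')\cap R$. ∎

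**Lemma 4.2.** *If $e$ and $f$ are parallel, there are pairwise parallel edges $e=e_0,\dots,e_k=f$ such that consecutive ones lie in a common spherical residue.*

*Proof.* Write $e=(x,x')$ and $f=(y,y')$. Suppose that $e_i=(x_i,x_i')$ has been constructed and is parallel to $f$. If $x_i=y$, then $e_i=f$ by (1.1), and we stop.

Otherwise choose a neighbour $v$ of $x_i$ in $I(x_i,y)$. Then $v\ne x_i'$, and both $v$ and $x_i'$ are closer to $y'$ than $x_i$ is. By Theorem A(1) and Lemma 2.2, the edges from $x_i$ to $v$ and to $x_i'$ have distinct names and span a spherical residue $R$. Put $e_{i+1}=\pi_R(f)$. By Lemma 4.1, it is an edge parallel to both $e_i$ and $f$. Its initial vertex $x_{i+1}=\pi_R(y)$ lies in $I(x_i,y)$, and it differs from $x_i$ because $v\in R$. So the process terminates.

The $x_i$ lie in order on a geodesic from $x$ to $y$. We have $d(x_i',x_{i+1}')=d(x_i,x_{i+1})$ and $d(x',y')=d(x,y)$. Hence the $x_i'$ lie on a geodesic from $x'$ to $y'$, with the same spacing. For $i<j$,
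$$d(x_i,x_j')\ge d(x,y')-d(x,x_i)-d(x_j',y')=d(x_i,x_j)+1.$$
Similarly $d(x_i',x_j)\ge d(x_i,x_j)+1$. Thus $e_i$ and $e_j$ satisfy (1.1). ∎

### 4.2. The geometry of $D$

A spherical residue is an $\ell^1$-product $F_1\times\cdots\times F_k$, indexed by the irreducible components of its type. Each *factor* $F_j$ is either a line or *dihedral*, meaning a copy of $X_{st}$ with $3\le m_{st}<\infty$.

To each factor $F$ attach a metric cone $\widehat F$, and to each point of $\widehat F$ a residue of $F$, as follows.

- If $F$ is a line, $\widehat F$ is a union of rays with a common apex, one ray for each vertex of $F$. A point of an open ray is assigned the corresponding vertex.
- If $F$ is dihedral with label $m$, $\widehat F$ is the Euclidean cone on $\Theta_m$, whose edges are given length $\pi/m$. A point on the open ray over a vertex of $\Theta_m$ is assigned that line. A point in the open sector over an edge of $\Theta_m$ is assigned that vertex of $F$.

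In both cases the apex is assigned $F$ itself. We use two known facts about the Moussong metric $d_D$.

**(D1)** $D$ is a piecewise Euclidean complex with finitely many shapes of cells, and $A$ acts on it by isometries. For locally reducible $A$, it is CAT(0) [Ch, Theorem 3.2].

**(D2)** If $R_p=F_1\times\cdots\times F_k$, then a small ball about $p$ is isometric to a ball about the apex of
$$E\times\widehat F_1\times\cdots\times\widehat F_k,$$
where $E$ is the tangent cone at $p$ of the subcomplex $\{q:R_q\supseteq R_p\}$. For $q=(\xi,q_1,\dots,q_k)$ in this ball, $R_q$ is the product of the residues assigned to the $q_j$. In particular, $R_q\subseteq R_p$.

Fact (D2) is the usual orthogonal join decomposition of links [CD, §4.4]. It holds because each block of $D$ is the part of a Coxeter polytope lying in a Weyl chamber. Near a point whose stabilizer has type $T$, such a block is the orthogonal product of its fixed face with the Weyl chamber of type $T$.

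A geodesic of $D$ is a finite concatenation of straight segments in simplices [BH, I.7]. Taking the endpoints and midpoints of these segments gives:

**(D3)** Every geodesic $[p,q]$ has a subdivision $p=p_0,\dots,p_n=q$ such that, for each $i$, one of $R_{p_i}$ and $R_{p_{i+1}}$ contains the other.

For a vertex $x$ and an edge $e$ of $X$, put
$$K_x=\{p:x\in R_p\},\qquad K_e=\{p:e\subseteq R_p\}.$$
These are finite connected subcomplexes, being cones with apex $\{x\}$ and the line of $e$ respectively. Also $K_x=xK_1$.

**Proposition 4.3.** *Let $e$ and $f$ be parallel, and let $p\in K_e$ and $q\in K_f$. Then $R_o$ contains an edge parallel to $e$ for every $o\in[p,q]$.*

*Proof.* By Zorn's lemma, the sequence from Lemma 4.2 lies in a maximal set $\mathcal Z$ of pairwise parallel oriented edges. Let $Z$ be the subcomplex $\bigcup_{e'\in\mathcal Z}K_{e'}$. If two edges lie in a spherical residue $R$, their complexes share the vertex $R$ of $D$. So $K_e$ and $K_f$ lie in one component of $Z$.

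A connected, locally convex subcomplex of $D$ is convex, by (D1) and [BH, II.4.14]. It therefore suffices to show that $Z$ is locally convex.

Let $o\in Z$ and $R=R_o$. Since $R$ is an $\ell^1$-product, two of its edges are parallel exactly when they run in the direction of the same factor and have parallel projections to that factor. Hence all edges of $\mathcal Z$ in $R$ run in the direction of a single factor $F$. Their projections form a nonempty set $\mathcal E$ of pairwise parallel edges of $F$.

By Lemma 4.1, two edges of $R$ that project to the same edge of $F$ are parallel to exactly the same edges of $X$. By maximality, $\mathcal Z$ contains every edge of $R$ that projects into $\mathcal E$.

So in the coordinates of (D2), the set $Z$ is the product of all the other coordinates with one subset of $\widehat F$. This subset consists of the points whose assigned residue contains an edge of $\mathcal E$. If $F$ is a line, it is the apex. If $F$ is dihedral, it is the cone on a set of vertices of $\Theta_m$, and these are pairwise at distance at least $\pi$ by Lemma 2.3. In both cases the subset is convex. ∎

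**Lemma 4.4.** *Let $o\in[p,q]$ with $R_o\subseteq R_p$, and let $x\in R_q$. Then $\pi_{R_p}(x)\in R_o$.*

*Proof.* Put $z=\pi_{R_p}(x)$ and suppose $z\notin R_o$. Let $e=(z,z')$ be the first edge of a geodesic from $z$ to $\pi_{R_o}(z)$. By convexity $e\subseteq R_p$, so $p\in K_e$. The gate property of $R_p$ gives $x\in H(e)$. The gate property of $R_o$ gives $R_o\cap H(e)=\emptyset$.

Let $U\subseteq D$ be the set of points whose residue meets $H(e)$, and let $U'$ be the set of points whose residue meets $A\setminus H(e)$. These are closed subcomplexes covering $D$. Since $o\in U'$ and $q\in U$, the segment $[o,q]$ contains a point $o'\in U\cap U'$.

The residue $R_{o'}$ is connected, so it contains an edge $f$ leaving $H(e)$. This edge is parallel to $e$. Since $o\in[p,o']$, Proposition 4.3 shows that $R_o$ meets $H(e)$, a contradiction. ∎

### 4.3. Proof of Theorem A(2)

Let $c:[0,1]\to D$ parametrize $[p,q]$, and let $x\in R_p$. Partially order $A$ by declaring $u\preceq v$ if $u\in I(x,v)$. Put $z(t)=\pi_{R_{c(t)}}(x)$.

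Fix $t$. For $t'$ close to $t$ we have $R_{c(t')}\subseteq R_{c(t)}$. If $t'>t$, the gate property gives $z(t)\preceq z(t')$. If $t'<t$, then Lemma 4.4, applied to the segment from $c(t)$ back to $p$, gives $z(t)\in R_{c(t')}$. Hence $z(t')=z(t)$.

So $z$ is nondecreasing at every point, from both sides. It follows that $z$ is nondecreasing. Indeed, for $t_0<t_1$, the supremum of $\{t\in[t_0,t_1]:z(t_0)\preceq z(t)\}$ belongs to this set and equals $t_1$. Finally, $z(1)\preceq y$ for every $y\in R_q$. ∎

In the situation of Theorem A(2), the distances from $x$ and from $\pi_{R_o}(x)$ differ by a constant on $R_q$. Therefore
$$\pi_{R_q}(x)=\pi_{R_q}\bigl(\pi_{R_o}(x)\bigr)\qquad\text{for } x\in R_p. \tag{4.1}$$

## 5. Tame maps

Let $\psi$ be a $1$-Lipschitz self-map of the vertex set of a connected graph. Its *drift*
$$\rho(\psi)=\lim_{n\to\infty} d(z,\psi^nz)/n$$
exists by subadditivity, is independent of $z$, and is at most $d(z,\psi z)$. Put
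$$M(\psi)=\{z:d(z,\psi z)=\rho(\psi)\}.$$

A *$\psi$-shift* replaces $z$ by a vertex $w\in I(z,\psi z)$. It does not increase displacement, since
$$d(w,\psi w)\le d(w,\psi z)+d(z,w)=d(z,\psi z).$$
In particular, if $z\in M(\psi)$, then every shift of $z$ is joined to $z$ by an edge path in $M(\psi)$.

A set is *$C$-connected* if any two of its points are joined by a finite sequence in the set with steps of length at most $C$. Call $\psi$ **tame** if:

- **(T1)** every vertex can be moved into $M(\psi)$ by finitely many shifts;
- **(T2)** $M(\psi)$ is $C$-connected.

Let $g\in A$ act on $X$ by left multiplication. Its drift is $\tau(g)$, and the displacement of $z$ is $|z^{-1}gz|$. Shifts of $z$ correspond exactly to cyclic shifts of $z^{-1}gz$. Since $\tau(g)=\inf|g^n|/n$, we have $|g|=\tau(g)$ exactly when $|g^n|=n|g|$ for all $n\ge1$. **So Theorem B follows once every $g\in A$ is shown to be tame.**

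### 5.1. Dihedral groups

**Lemma 5.1.** *If $3\le m=m_{st}<\infty$, then every $g\in A_{st}$ is tame on $X_{st}$.*

*Proof.* **(T1).** Shift $z$ until no sequence of shifts lowers its displacement. Let $w$ be a geodesic word for $z^{-1}gz$. Then all cyclic permutations of $w$ are geodesic.

If $w$ is positive or negative, its powers are geodesic. Otherwise, after a further shift, the first and last letters of $w$ have opposite signs. Then $w^n$ is freely reduced and has the same $\ell^\pm$ as $w$, so it is geodesic by Fact 2.1. In both cases we have reached $M(g)$.

**(T2).** Let $\Delta$ be the alternating positive word of length $m$. We use the standard Garside theory of $A_{st}$ [BS]. The positive monoid has left greatest common divisors, written $\wedge$. Conjugation by $\Delta$ permutes $\{s,t\}$. Every element has a unique expression
$$x_1\cdots x_l\,\Delta^r\qquad(l\ge0,\ r\in\mathbb Z), \tag{5.1}$$
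where each $x_i$ is a positive alternating word of length between $1$ and $m-1$, and $x_{i+1}$ starts with the last letter of $x_i$.

Right multiplication by $\Delta^{\pm1}$ preserves $M(g)$ and moves vertices a distance $m\le C$. Let $z,z'\in M(g)$.

*Case 1: $g$ has a positive conjugate.* By exponent sums, $M(g)$ is the set of $u$ for which $u^{-1}gu$ is positive. We use the convexity argument of Elrifai and Morton [EM].

After multiplying $z'$ by a power of $\Delta$, we may assume that $c=z^{-1}z'$ is positive. Put $a=z^{-1}gz$ and $b=z'^{-1}gz'$, so that $ac=cb$. The element $c_1=c\wedge\Delta$ left-divides both $ac$ and $a\Delta$. Hence it left-divides $ac\wedge a\Delta=ac_1$, which means that $zc_1\in M(g)$. We have $|c_1|\le m$, and $c_1\ne1$ unless $c=1$. Induction on $|c|$ finishes this case. If $g$ has a negative conjugate, use $M(g)=M(g^{-1})$.

*Case 2: $g$ has no positive or negative conjugate.* Let $\overline X$ be the quotient of $X_{st}$ by right multiplication by $\langle\Delta\rangle$. The bi-infinite positive alternating paths project to directed $m$-cycles in $\overline X$. These are embedded, as the exponent sum modulo $m$ shows. Each edge lies on one such cycle and each vertex on two.

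Let $\mathcal T$ be the incidence graph between the vertices of $\overline X$ and these cycles. Non-backtracking paths in $\mathcal T$ from the base vertex to vertices of $\overline X$ correspond to the sequences $x_1,\dots,x_l$ in (5.1). By uniqueness, $\mathcal T$ is a tree. The group $A_{st}$ acts on it on the left.

Let $w$ be a geodesic word for $z^{-1}gz$. The bi-infinite path through $z$ labelled $\cdots www\cdots$ is a $g$-invariant geodesic with all its vertices in $M(g)$. Both signs occur in $w$. By Fact 2.1, the maximal alternating subwords of constant sign along this path have length at most $m-1$. Each runs along a proper arc of a cycle, and consecutive ones run in different cycles.

The path therefore determines a bi-infinite geodesic of $\mathcal T$ along which $g$ translates. This must be the axis of $g$. The same holds for $z'$. So the two paths contain vertices in a common coset of $\langle\Delta\rangle$, which proves (T2). ∎

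### 5.2. Products

Call a map between two factors *thin* if its image lies in a line and it sends each edge to a vertex or to an edge of the same sign. Call it *basic* if it is thin or is a label-preserving isomorphism of dihedral factors. Basic maps are $1$-Lipschitz and closed under composition.

A map $\prod_jF_j\to\prod_iF_i'$ between spherical residues is *split* if there is a partially defined injection $\nu$ on the indices $i$ with the following property. The $i$-th output coordinate is a basic map of the input coordinate $\nu(i)$ when $\nu(i)$ is defined, and is constant otherwise. Split maps are also $1$-Lipschitz and closed under composition.

**Lemma 5.2.** *For all $p,q\in D$, the restriction of $\pi_{R_q}$ to $R_p$ is split.*

*Proof.* By (D3) and (4.1), it suffices to treat the inclusion and the gate map for nested spherical residues $R'\subseteq R=\prod F_j$. Here $R'=\prod F_j'$, where $F_j'$ is a vertex, a line, or all of $F_j$. Both maps act coordinatewise.

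The only point to check is that the gate map from a dihedral factor onto one of its lines is thin. By Lemma 4.1, an edge that is not collapsed is parallel to its image. By Lemma 2.3, the two have the same sign. ∎

**Lemma 5.3.** *Every split self-map $\psi$ of a spherical residue is tame.*

*Proof.* The partial injection $\nu$ divides the factors into chains and cycles, and $\psi$ is the product of its restrictions to these blocks. Drift and displacement add over blocks, so $M(\psi)$ is the product of the corresponding sets. A shift in one block is a shift in the product. We may therefore assume that there is a single block, with $k\le|S|$ factors.

If the block is a chain, then $\psi^k$ is constant. Its value is the unique fixed point of $\psi$, and it is reached by repeating the shift $z\mapsto\psi z$. So $\psi$ is tame.

Suppose the block is a cycle. Then $(\psi z)_{j+1}=f_j(z_j)$ for basic maps $f_j:F_j\to F_{j+1}$, with indices modulo $k$. Distinct factors have disjoint sets of labels. So if some $f_j$ is a label-preserving isomorphism of dihedral factors, then $k=1$ and $\psi$ is a left multiplication. Lemma 5.1 applies in that case.

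Otherwise all $f_j$ are thin. Choose a line $L\subseteq F_1$ containing the image of $f_k$, and identify it with $\mathbb Z$ using its orientation. The map $f=f_k\cdots f_1|_L$ satisfies
$$f(t+1)-f(t)\in\{0,1\}.$$
For $t\in L$, put
$$\iota(t)=\bigl(t,\ f_1(t),\ \dots,\ f_{k-1}\cdots f_1(t)\bigr).$$
Then $\psi^k\iota(t)=\iota(f(t))$. Also $\psi\iota(t)$ differs from $\iota(t)$ only in the first coordinate, so the displacement of $\iota(t)$ is $|f(t)-t|$.

Replacing one coordinate $z_{j+1}$ by $f_j(z_j)$ is a shift. Doing this to coordinates $1,2,\dots,k$ in turn moves any vertex to some $\iota(t)$, and moves $\iota(t)$ to $\iota(f(t))$.

Put $t_n=f^n(t)$. This sequence is monotone. The integers $|t_{n+1}-t_n|$ are nonincreasing, so they eventually equal a constant $b$. The $1$-Lipschitz map $f_k\cdots f_j$ sends the $j$-th coordinate of $\iota(t_n)$ to $t_{n+1}$. Hence
$$d\bigl(\iota(t_0),\psi^{kn}\iota(t_0)\bigr)=d\bigl(\iota(t_0),\iota(t_n)\bigr)\ge k\,|t_{n+1}-t_1|.$$
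It follows that $\rho(\psi)\ge b$. So $\iota(t_n)\in M(\psi)$ for large $n$, which proves (T1).

Every point of $M(\psi)$ can be shifted to some $\iota(t)\in M(\psi)$. Since $f(t)-t$ is nonincreasing, the set $\{t:|f(t)-t|\le\rho(\psi)\}$ is an interval. Finally, $d(\iota(t),\iota(t+1))\le k\le C$. This proves (T2). ∎

## 6. Proof of Theorem B

Fix $g\in A$, and write $\delta(z)=d(z,gz)$. Let $\operatorname{Min}(g)$ be the set of points of $D$ at which $d_D(p,gp)$ attains its infimum. It is convex, and it consists of the points that are fixed by $g$ or lie on an axis of $g$ [BH, II.6.2 and II.6.8].

**Lemma 6.1.** *Every $x\in A$ can be moved by $g$-shifts into $R_p$ for some $p\in\operatorname{Min}(g)$.*

*Proof.* Let $\mathcal C$ be the set of vertices reachable from $x$ by shifts. For $z\in\mathcal C$, the conjugates $z^{-1}gz$ have length at most $\delta(x)$, so there are finitely many of them. Since $K_z=zK_1$ and $K_1$ is compact, the function $p\mapsto d_D(p,gp)$ attains a minimum on $\bigcup_{z\in\mathcal C}K_z$. Say it does so at $p\in K_z$, with $z\in\mathcal C$.

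If $gp=p$, we are done. Otherwise let $o$ be the midpoint of $[p,gp]$. By Theorem A(2), $\pi_{R_o}(z)\in I(z,gz)$, so $o$ also lies in the union above. Minimality gives
$$d_D(o,go)\ge d_D(p,gp)=d_D(o,gp)+d_D(gp,go).$$
So the segments $g^i[p,gp]$ concatenate to a local geodesic. In a CAT(0) space this is a geodesic, and hence an axis of $g$. Thus $p\in\operatorname{Min}(g)$ and $z\in R_p$. ∎

**Lemma 6.2.** *Let $p\in\operatorname{Min}(g)$ and $R=R_p$. Every vertex of $R$ can be moved into $M(g)$ by $g$-shifts. The set $M(g)\cap R$ is nonempty and $C$-connected.*

*Proof.* Define $\psi:R\to R$ by
$$\psi(z)=g^{-1}\pi_{gR}(z).$$
We have $gR=R_{gp}$, and left multiplication preserves labels. So $\psi$ is split by Lemma 5.2, and tame by Lemma 5.3. The gate property gives
$$\delta(z)=d(z,gR)+d(z,\psi z). \tag{6.1}$$

If $w\in I(z,\psi z)$, then $gw\in I(\pi_{gR}(z),gz)\subseteq I(z,gz)$. So a $\psi$-shift is a $g$-shift followed by translation by $g^{-1}$. Translation by $g$ preserves $\delta$ and carries $g$-shifts to $g$-shifts. This gives the first of two observations.

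> (i) $\psi$-shifts do not increase $\delta$. If $z$ can be moved to $w$ by $\psi$-shifts, then it can be moved to some $g^jw$ by $g$-shifts.

Let $z\in R$ and put $z_i=\psi^iz$. The points $p,gp,g^2p,\dots$ lie in order on a geodesic, which may be constant. By (4.1) and induction, $\pi_{g^iR}(z)=g^iz_i$. By Theorem A(2),
$$d(z,g^{i+1}z_{i+1})=d(z,g^iz_i)+d(z_i,gR).$$
Summing over $i$ and using the gate property of $g^nR$, we get
$$d(z,g^nz)=\sum_{i=0}^{n-1}d(z_i,gR)+d(z,\psi^nz). \tag{6.2}$$

The integer sequences $\delta(z_i)$ and $d(z_i,\psi z_i)$ are nonincreasing. Let $\delta_\infty$ and $b_\infty$ be their eventual values. Divide (6.2) by $n$, let $n\to\infty$, and use (6.1). This gives
$$\delta_\infty-\tau(g)=b_\infty-\rho(\psi).$$
Hence we have the second observation.

> (ii) $\psi^iz\in M(g)$ for all large $i$ if and only if $\psi^iz\in M(\psi)$ for all large $i$.

By tameness, any $z\in R$ can be moved into $M(\psi)$ by $\psi$-shifts. By (ii), repeating the shift $w\mapsto\psi w$ then moves it into $M(g)\cap R$. So this set is nonempty, and (i) gives the first assertion.

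Now let $z,z'\in M(g)\cap R$. By (i), each is joined to all its $\psi$-iterates by edge paths in $M(g)\cap R$. By (ii), for large $i$ the vertices $\psi^iz$ and $\psi^iz'$ lie in $M(\psi)$. Join them by a finite sequence in $M(\psi)$ with steps of length at most $C$. Apply a high power of $\psi$ to this sequence. Its steps do not get longer, and by (ii) the new sequence lies in $M(g)\cap R$. This proves $C$-connectedness. ∎

We can now show that $g$ is tame. Property (T1) follows from Lemmas 6.1 and 6.2.

For (T2), let $z,z'\in M(g)$. By Lemma 6.1, we may move them along edge paths in $M(g)$ so that $z\in R_p$ and $z'\in R_q$, with $p,q\in\operatorname{Min}(g)$. Subdivide $[p,q]\subseteq\operatorname{Min}(g)$ as in (D3). By Lemma 6.2, each set $M(g)\cap R_{p_i}$ is nonempty and $C$-connected. Consecutive sets are nested, so their union is $C$-connected. It contains $z$ and $z'$. This proves Theorem B. ∎

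## 7. Proof of Corollary C

**(1)** Form a graph on the words of length at most $n$, joining $u$ to $v$ if $c^{-1}uc=v$ in $A$ for some $c$ with $|c|\le C$. A cyclic shift can be performed one letter at a time without exceeding the initial length. By Theorem B(1) and (3), two words represent conjugate elements exactly when they lie in the same component.

The graph has $2^{O(n)}$ vertices. Adjacency is decidable in polynomial time, because the word problem in $A$ is solvable in quadratic time [BCHMR, Theorem 1.1]. Searching the graph gives the time bound. Guessing a path one vertex at a time uses polynomial space, and Savitch's theorem removes the nondeterminism.

**(2)** Join two vertices of $M(g)$ when they are at distance at most $C$. The resulting graph is connected and locally finite. The centralizer of $g$ acts freely on its vertices, and the orbits are the fibres of $z\mapsto z^{-1}gz$.

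The quotient is the finite graph of minimal conjugates of $g$, with an edge labelled $c$ from $u$ to $c^{-1}uc$ whenever $|c|\le C$ and both ends are minimal. This graph is computable by (1). The labels of the loops at a vertex $u$ are exactly the elements of the centralizer of $u$. So generators of the fundamental group of this graph give generators of that centralizer. Conjugating them gives generators for the centralizer of $g$.

**(3)** If $u^k=g$, then $\tau(u)=\tau(g)/k$. By Theorem B(2), $u$ is conjugate to an element of length at most $|g|/k$. It suffices to test, for each $v$ with $|v|\le|g|/k$, whether $v^k$ is conjugate to $g$.

**(4)** Since $D$ is contractible, $A$ has a finite-dimensional classifying space [CD]. So an abelian subgroup $B$ is torsion-free of finite rank $k$, and embeds in $B\otimes\mathbb R\cong\mathbb R^k$.

On $B$, the function $\tau$ is subadditive and satisfies $\tau(b^n)=|n|\tau(b)$. It therefore extends to a seminorm on $\mathbb R^k$. By Theorem B(2), $\tau(b)\ge1$ for $b\ne1$. Hence $B$ is discrete in $\mathbb R^k$, and so is a lattice.

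If the seminorm were degenerate, its open unit ball would have infinite volume. By Minkowski's theorem it would then contain a nontrivial element of $B$, which is impossible. So the seminorm is a norm, and the inequality $|b|\ge\tau(b)$ shows that $B$ is undistorted.

Finally, suppose that the translation numbers of the nontrivial elements of a group are bounded away from zero. Conner [Co, Theorem 3.4] proved that every solvable subgroup of finite cohomological dimension is then virtually $\mathbb Z^n$. By Theorem B(2), this applies to all solvable subgroups of $A$. ∎
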